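\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{question}[subsection]{Question}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\Mb{\overline{\mathcal{M}}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}

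\title[Bad reduction of moduli of curves with level structure]{Bad reduction of moduli of curves with full level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katz and Mazur showed that the modular curve of full level $p^n$ over $\ZZ[\zeta_{p^n}]$ has a reduced fiber in characteristic $p$, made of Igusa curves. We study the same fiber for the normalization of $\Mb_g$ in the moduli of curves with full level $p^n$ structure. Its components are indexed by Lagrangian subgroups, and it is reduced exactly when $g\le 3$. At prime level, for every $g$ and all sufficiently large $p$, we prove that each component has multiplicity
\[
p^{\lceil (g-2)(g-3)/(6g-4)\rceil}.
\]
For all $p$ and $n$ we prove a lower bound that is exponential in $g$ and, for $g\ge4$, in $n$. It follows that semistable models require large wildly ramified base extensions. We also show that the reducedness theorem of Katz and Mazur characterizes generically ordinary Shimura subvarieties of $\cA_g$.
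\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Abramovich, Corti and Vistoli \cite{ACV} used twisted curves to compactify the moduli of genus $g$ curves with level $N$ structure over $\ZZ[1/N]$. By work of Abramovich, Olsson and Vistoli \cite{AOV}, the ambient stack $\overline{\cK}_{g,0}(\cB\mu_N^{2g})$ of twisted stable maps is proper and flat over all of $\ZZ$. In genus $1$, Niles \cite{Ni} identified the closure of the locus of level structures with the model of Katz and Mazur \cite{KM}. That model is the normalization of $\Mb_{1,1}$ in the level cover. Over $\ZZ[\zeta_{p^n}]$, its fiber in characteristic $p$ is a reduced union of Igusa curves.

The appendix of \cite{Ni} asks for a corresponding theory in higher genus. Chai and Norman \cite{CN} had shown that the Katz--Mazur definition is not flat there. Wake \cite{W} and Guan \cite{Gu} repaired the definition for certain group schemes of rank $p^2$. Recent progress on integral models concerns genus $1$ \cite{T}, or Shimura varieties of parahoric or $\Gamma_1(p)$-type level \cite{YZZ,PR}. In this paper we compute what the bad fiber of the normal model is in higher genus. The answer is quite different from the one in genus $1$.

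Let $g\ge2$ and $N=p^n$ with $n\ge1$, and let $\zeta$ be a primitive $N^{\mathrm{th}}$ root of unity. Let $\cM_g(N)$ be the stack over $\QQ(\zeta)$ of smooth curves with a symplectic level $N$ structure. Let $\Mb_g(N)$ be the normalization of $\Mb_g\otimes\ZZ[\zeta]$ in $\cM_g(N)$. Additional level structure prime to $p$ is \'etale over $\cM_g$ in characteristic $p$, so it would not change the multiplicities below. Put
\[
\gamma_g:=\frac{(g-2)(g-3)}{6g-4}=\frac{\dim\cA_g-\dim\cM_g}{\dim\cM_g+1}.
\]
Our first result holds for every prime and every level.

\begin{theorem}\label{firstfiber}
The irreducible components of the geometric fiber of $\Mb_g(N)$ in characteristic $p$ are indexed by the Lagrangian direct summands of $(\ZZ/N)^{2g}$. Each is generically purely inseparable over the Igusa cover of $\cM_g$. They all have the same multiplicity $e_g(N)$, which is a power of $p$. Moreover:
\begin{itemize}
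\item[(i)] $e_g(N)=1$ if and only if $g\le3$;
\item[(ii)] $\displaystyle e_g(N)\ \ge\ \frac{2N^{\gamma_g}}{n(g^2+g+2)}$.
\end{itemize}
\end{theorem}

This is proved as Theorem \ref{fiber}. The list of components comes from Ekedahl's monodromy theorem and a computation of inertia. For (ii), we observe that the inertia group has the same size as for $\cA_g$, but acts on a valuation ring with only $3g-2$ generators. An estimate for the different then forces ramification.

Our main result determines the multiplicity at large prime level.

\begin{theorem}\label{firstexact}
For every $g\ge2$ there is a constant $p_0(g)$ such that
\[
e_g(p)=p^{\lceil\gamma_g\rceil}\qquad\text{for all primes }p>p_0(g).
\]
\end{theorem}

So for large $p$ the multiplicity is $1$ for $g\le3$, it is $p$ for $4\le g\le10$, it is $p^2$ for $11\le g\le16$, and so on. This is proved as Theorem \ref{exact}. We break the level cover into layers, each of which, apart from the first and the last, is an approximate Frobenius in $3g-2$ variables. One of these variables is the uniformizer. The number of layers is governed by the relative position of the Frobenius translates of a single linear space. We show that they are in general position by using the quadrics containing a general canonical curve.

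Section \ref{compare} draws two consequences. First, for $g\ge4$ and $N>2$, the closure of $\cM_g(N)$ in the stack of twisted stable maps is non-normal along every component of its bad fiber. Thus the comparison theorem of \cite{Ni} fails already in codimension one. Second, a semistable model of $\Mb_g(N)$, or even a semistable alteration, can exist only over a base extension whose ramification index is divisible by $e_g(N)$.

The same method explains which families do behave as in \cite{KM}. For a subvariety $X\subset\cA_g$, one defines multiplicities $e_X(p^n)$ along a generically smooth component of its reduction at an unramified prime; see \S\ref{other}.

\begin{theorem}\label{firstspecial}
Let $p$ be odd. Then $e_X(p^n)=1$ for all $n$ if and only if $X$ is a special subvariety and the chosen component is generically ordinary.
\end{theorem}

This is proved as Theorem \ref{special}, using the linearity theorems of Noot and Moonen.

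The closest earlier work known to us is the following. Dwork and Ogus \cite{DO} found the same threshold $g\ge4$ for the failure of canonical lifts of Jacobians to be Jacobians modulo $p^2$. The vector $A$ in \S\ref{primelevel} is a form of their obstruction. Farb, Kisin and Wolfson \cite{FKW} used the Kummer description of level covers over the ordinary locus, with a count of differentials, to compute essential dimension. Our proof of Theorem \ref{firstfiber}(i) is in a similar spirit. The linear space in Definition \ref{space} is the image of Kato's refined Swan conductor \cite{Ka}.

We do not find the moduli interpretation of the flat closure that is requested in \cite{Ni}. We also do not make $p_0(g)$ explicit, and for $n\ge2$ and $g\ge4$ we do not determine $e_g(p^n)$.

\section{Review of level covers and periods}

\subsection*{Multiplicities as ramification indices}

\begin{notation}\label{local}
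Let $k=\overline{\FF}_p$ and $W=W(k)$. For $R=W[\![t_1,\dots,t_m]\!]$, let $\cO_K$ be the completed strict henselization of $R$ at the prime $(p)$, with fraction field $K$. Its residue field $\kappa$ is a separable closure of $\kappa_0:=\Frac k[\![t]\!]$. The elements $t_1,\dots,t_m$ form a $p$-basis of $\kappa$.
\end{notation}

Let $\cX$ be a smooth scheme or Deligne--Mumford stack over $W$, and let $\eta$ be a generic point of its special fiber. Let $J$ be a principally polarized abelian scheme on a neighborhood of $\eta$. Let $R$ be the complete local ring of $\cX$ at any closed point of the closure of $\eta$, and put
\[
L:=K(J[N]).
\]
This field contains $\zeta$ by the Weil pairing.

By excellence, $\operatorname{Spec}\cO_K\to\cX$ is a regular morphism. Normalization commutes with regular base change. Consider the normalization of $\cX\otimes W[\zeta]$ in the symplectic level $N$ cover. It follows that its inertia group at a point above $\eta$ is $\Gal(L/K(\zeta))$. It also follows that every component of its special fiber above $\eta$ has multiplicity
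\begin{equation}\label{mult}
e(L/K(\zeta)).
\end{equation}

\subsection*{Periods of a maximally degenerate curve}

When discussing $\cM_g$ we put
\[
m=3g-3,\qquad r=\frac{g(g+1)}2,\qquad s=r-m=\frac{(g-2)(g-3)}2,
\]
so that $\gamma_g=s/(m+1)$.

Let $\Gamma$ be a connected trivalent graph of first Betti number $g$. Gluing copies of $(\PP^1;0,1,\infty)$ according to $\Gamma$ gives a stable curve over $\ZZ$. Its universal deformation ring is $\ZZ[\![t]\!]$, with one variable $t_e$ for each of the $m$ edges. Let $J$ be the Jacobian over $\ZZ[\![t]\!][1/\prod t_e]$. We recall the following from \cite[III.5--III.8]{FC} and \cite{I}. There is a period homomorphism
\[
q:\Sym^2H_1(\Gamma,\ZZ)\longrightarrow \ZZ[\![t]\!][1/\textstyle\prod t_e]^\times
\]
with these properties, where $x_1,\dots,x_g$ is a basis of $H_1(\Gamma,\ZZ)$ and $q_{ij}=q(x_ix_j)$:
\begin{itemize}
\item the order of $q(xx')$ along $t_e=0$ is $e(x)e(x')$, where $e(x)$ is the coefficient of the oriented edge $e$ in $x$;
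\item $J[N]$ is the extension of $(\ZZ/N)^g$ by $\mu_N^g$ with Kummer classes $q_{ij}$;
\item in analytic coordinates the series converge for small complex $t$, and $q_{ij}=\exp(2\pi\sqrt{-1}\,\tau_{ij})$ for a period matrix $\tau$.
\end{itemize}

\begin{lemma}\label{periods}
We can choose $\Gamma$, the coordinates $t$, and a basis of $\Sym^2H_1(\Gamma,\ZZ)$ whose image under $q$ is
\[
t_1,\dots,t_m,\ u_1,\dots,u_s,\qquad u_i\in\ZZ[\![t]\!]^\times.
\]
For every prime $p$, the logarithmic differentials of these $r$ elements are linearly independent over $\FF_p$ in $\Omega^1_\kappa$.
\end{lemma}

\begin{proof}
Triangulate the sphere with vertices $0,\dots,g$ and edges
\[
0i\ \ (1\le i\le g),\qquad 1i\ \ (2\le i\le g),\qquad i(i+1)\ \ (2\le i<g).
\]
Let $\Gamma$ be the dual graph, and let $x_i$ be the cycle around the vertex $i\ge1$. The edge dual to $ij$ defines the linear form $\pm(x_i^*-x_j^*)$, where $x_0^*=0$. The squares of the forms $x_i^*-x_j^*$, for all $0\le i<j\le g$, are a basis of $\Hom(\Sym^2H_1,\ZZ)$. Under $q$, the element of the dual basis indexed by $ij$ goes to a unit times $t_{ij}$ if $ij$ is an edge, and to a unit otherwise. Absorbing units into the coordinates gives the first claim.

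Suppose that $\sum_{i\le j}c_{ij}\,d\log q_{ij}=0$ with $c_{ij}\in\FF_p$. The residue along $t_{0i}=0$ is $c_{ii}$, so $c_{ii}=0$. Now restrict to $t_{01}=\dots=t_{0g}=0$. The generic curve there is a general rational curve with $g$ nodes, obtained by gluing pairs $a_i,b_i\in\PP^1$. For $i\ne j$, the period $q_{ij}$ becomes the cross-ratio of $a_i,b_i,a_j,b_j$. The residue along $a_i=a_j$ then gives $c_{ij}=0$.
\end{proof}

\begin{corollary}\label{inertia}
For the universal Jacobian we have $L=K(\zeta,t^{1/N},u^{1/N})$, and $\Gal(L/K(\zeta))\cong(\ZZ/N)^r$.
\end{corollary}

\begin{proof}
The field $K(\zeta)$ has residue field $\kappa$. By Lemma \ref{periods}, the units $t_j,u_i$ are therefore independent modulo $p^{\mathrm{th}}$ powers in $K(\zeta)$. Apply Kummer theory.
\end{proof}

\section{Generalities on wild ramification}

Throughout this section $F$ is a complete discretely valued field of characteristic $0$, with normalized valuation $v_F$. Its residue field $\kappa_F$ is separably closed of characteristic $p$, and $[\kappa_F:\kappa_F^p]=p^m$. Every finite extension of $F$ has the same properties, with the same $m$.

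\subsection*{Degree versus ramification index}

\begin{proposition}\label{different}
Suppose that $p$ is a uniformizer of $F$. Let $E/F$ be a Galois extension of degree $D$ and ramification index $e$. Then
\[
D\le\bigl(e\cdot(\operatorname{ord}_pD+1)\bigr)^{m+1}.
\]
\end{proposition}

\begin{proof}
Let $\delta$ generate the different, and put $d=v_E(\delta)$. Since $\Tr(1/(pD))=1/p$ is not integral, $1/(pD)$ is not in the inverse different. Hence
\begin{equation}\label{upper}
d+1\le v_E(pD)=e\cdot(\operatorname{ord}_pD+1).
\end{equation}

Let $x_0$ be a uniformizer of $E$, and let $x_1,\dots,x_m$ lift a $p$-basis of $\kappa_E$. As $\kappa_E/\kappa_F$ is purely inseparable, these elements generate $\cO_E$ over $\cO_F$. View $B=\cO_E\otimes_{\cO_F}\cO_E$ as an algebra over the second factor. It is free of rank $D$, and is generated by the elements $z_i=x_i\otimes1-1\otimes x_i$.

For $\sigma\in\Gal(E/F)$, let $\mathrm{ev}_\sigma:B\to\cO_E$ send $x\otimes y$ to $\sigma(x)y$. By the definition of the different, the functional
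\[
\lambda(b)=\sum_\sigma\frac{\mathrm{ev}_\sigma(b)}{\sigma(\delta)}
\]
takes values in $\cO_E$, and $(b,b')\mapsto\lambda(bb')$ is a perfect pairing. Each $\sigma$ acts trivially on $\kappa_E$, so $\mathrm{ev}_\sigma(z_i)\in\fm_E$. Thus $\lambda$ maps the ideal $(z_0,\dots,z_m)^{d+1}$ into $\fm_E$. By perfectness, this ideal is zero in $B/\fm_EB$.

So $B/\fm_EB$ is spanned by the monomials in the $z_i$ of degree at most $d$. This gives $D\le(d+1)^{m+1}$, and we conclude by (\ref{upper}).
\end{proof}

\subsection*{Artin--Schreier equations with simple poles}

Assume now that $p$ is odd, and write $\wp(y)=y^p-y$. Let $f\in F$ satisfy $v_F(f)\ge-1$. We will use two elementary facts about a finite extension $E/F$.

First, if $y,y'\in E$ both satisfy $v_F\ge-1/p$, then
\begin{equation}\label{additive}
\wp(y\pm y')\equiv\wp(y)\pm\wp(y')\pmod{\cO_E}.
\end{equation}
Second,
\begin{equation}\label{split}
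Y^p-Y-f\text{ splits in }E\iff f\in\wp(E)+\cO_E.
\end{equation}
Indeed, suppose $\wp(y)\equiv f$. Then $v_F(y)\ge-1/p$. Substituting $Y=y+Z$ gives an integral polynomial with separable reduction $Z^p-Z-c$, which splits by Hensel's lemma.

\begin{definition}\label{space}
Let $f=(f_1,\dots,f_s)\in(\varpi^{-1}\cO_F)^s$, where $\varpi$ is a uniformizer. Let $a\in\kappa_F^s$ be the reduction of $\varpi f$. Define $V(f)\subset\kappa_F^s$ to be the span of $a$ and of the vectors $\partial a$, for all derivations $\partial$ of $\kappa_F$. It is independent of $\varpi$ and has dimension at most $m+1$.

For a subspace $V$, write $\phi V$ for the span of its image under the coordinatewise $p^{\mathrm{th}}$ power map. Put
\[
d_j(f)=\dim\bigl(V(f)+\phi V(f)+\dots+\phi^{j-1}V(f)\bigr).
\]
We call $f$ \textit{nondegenerate} if $d_j(f)=\min(s,j(m+1))$ for all $j\ge1$.
\end{definition}

\begin{proposition}\label{layers}
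Let $f$ be nondegenerate with $s\ge1$, and put $h=\lceil s/(m+1)\rceil$. Let $E$ be the splitting field of the polynomials $Y^p-Y-f_i$. Then
\[
[E:F]=p^s,\qquad e(E/F)=p^h,\qquad \kappa_F^{1/p^{h-1}}\subset\kappa_E\subset\kappa_F^{1/p^h}.
\]
\end{proposition}

\begin{proof}
We use induction on $h$. Suppose first that $s\le m+1$, so that $V(f)=\kappa_F^s$. Then all $a_i$ are nonzero, and the differentials $d(a_i/a_1)$ for $i\ge2$ are linearly independent. So these ratios are $p$-independent. If $\wp(y_i)=f_i$, then $v_F(y_i)=-1/p$ and $y_i/y_1$ reduces to $(a_i/a_1)^{1/p}$. The ramification index is therefore at least $p$, and the residue degree at least $p^{s-1}$. By (\ref{split}) the degree is at most $p^s$. So equality holds throughout, which proves the case $h=1$.

Now suppose $s>m+1$. Choose $m+1$ of the coordinates onto which $V(f)$ projects isomorphically. Call the corresponding entries of $f$ by the names $z_0,\dots,z_m$. Let $F'=F(y_0,\dots,y_m)$, where $\wp(y_j)=z_j$. By the first case, $F'/F$ has degree $p^{m+1}$ and ramification index $p$. It has uniformizer $1/y_0$ and residue field $\kappa_F^{1/p}$. The ratios $z_j/z_0$ give a $p$-basis of $\kappa_F$, and the ratios $y_j/y_0$ give one of $\kappa_{F'}$.

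Expand a remaining entry $f_i$ in terms of the first $p$-basis:
\[
f_i\equiv\sum_\alpha c_{i\alpha}^p\,z^\alpha\pmod{\cO_F},\qquad c_{i\alpha}\in\cO_F.
\]
Here $\alpha\in\ZZ^{m+1}$ satisfies $\sum_j\alpha_j=1$ and $0\le\alpha_j<p$ for $j\ge1$. Let $w_{ij}\in\kappa_F$ be the residue of
\[
\sum_\alpha\alpha_jc_{i\alpha}^p\,z^\alpha/z_j,
\]
that is, the formal derivative $\partial f_i/\partial z_j$. On the residue of $f/z_0$, the operators $z_j\partial/\partial z_j$ for $j\ge1$ act as a basis of the derivations of $\kappa_F$. Their sum over $j\ge0$ acts as the identity. Hence $V(f)$ is the graph of the matrix $w=(w_{ij})$.

We now rewrite $f_i$ over $F'$. Since $z_j=y_j^p(1-y_j^{1-p})$, we have
\[
z^\alpha\equiv y^{p\alpha}\Bigl(1-\sum_j\alpha_jy_j^{1-p}\Bigr)\pmod{\cO_{F'}};
\]
the omitted terms satisfy $v_{F'}\ge-p+2(p-1)>0$. Put $b_i=\sum_\alpha c_{i\alpha}y^\alpha$, choose lifts $\widetilde w_{ij}\in\cO_F$, and set
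\[
f_i'=b_i-\sum_j\widetilde w_{ij}\,y_j.
\]
Then $v_{F'}(f_i')\ge-1$, and
\[
f_i\equiv b_i^p-\sum_j\widetilde w_{ij}\,y_j=\wp(b_i)+f_i'\pmod{\cO_{F'}}.
\]
By (\ref{additive}) and (\ref{split}), $E$ is the splitting field over $F'$ attached to the vector $f'$, which has length $s-(m+1)$.

It remains to show that $f'$ is nondegenerate. The residues of $c_{i\alpha}$ and $\widetilde w_{ij}$ lie in $\kappa_F=\kappa_{F'}^p$, so all derivations of $\kappa_{F'}$ kill them. Therefore
\[
\partial f_i'/\partial y_j=w_{ij}^{1/p}-w_{ij},
\]
and $V(f')$ is the column space of $\phi^{-1}w-w$. On the other hand, $\phi^lV(f)$ is the graph of $\phi^lw$. Subtracting consecutive graphs gives, for $j\ge2$,
\[
d_j(f)=m+1+\operatorname{rank}\bigl(\phi w-w\mid\cdots\mid\phi^{j-1}w-\phi^{j-2}w\bigr)=m+1+d_{j-1}(f').
\]
So $f'$ is nondegenerate, and the induction hypothesis applies to $E/F'$.
\end{proof}

\section{Reduction mod $p$ of $\Mb_g(N)$}

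Recall that the \textit{Igusa cover} of the ordinary locus of $\cM_g\otimes k$ is the $\mathrm{GL}_g(\ZZ/N)$-torsor of trivializations of the \'etale quotient of $J[N]$. It is connected by a theorem of Ekedahl \cite{E}.

\begin{theorem}[Restatement of \ref{firstfiber}]\label{fiber}
The components of $\Mb_g(N)\otimes k$ are indexed by the Lagrangian direct summands of $(\ZZ/N)^{2g}$, and are generically purely inseparable over the Igusa cover. Their common multiplicity $e_g(N)$ is a power of $p$. It equals $1$ if and only if $g\le3$, and it is at least $N^{\gamma_g}/(n(r+1))$.
\end{theorem}

\begin{proof}
The cover $\cM_g(N)\to\cM_g$ is a torsor under $\mathrm{Sp}_{2g}(\ZZ/N)$. The stack $\Mb_g\otimes k$ is irreducible \cite{DM}, and its generic point $\eta$ is ordinary. By finiteness and a dimension count, every component of the special fiber lies over $\eta$. So the components correspond to the cosets of a decomposition group $H$.

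The group $H$ preserves the multiplicative part of $J[N]$, so it lies in the stabilizer $P$ of a Lagrangian summand. The kernel of $P\to\mathrm{GL}_g(\ZZ/N)$ has order $N^r$ and contains the inertia group. By Corollary \ref{inertia} it equals the inertia group. By Ekedahl's theorem $H$ surjects onto $\mathrm{GL}_g(\ZZ/N)$. Hence $H=P$, and the separable part of the residue field extension is the Igusa cover. This describes the components. The multiplicity is (\ref{mult}), which divides $N^r$.

If $g\le3$, then $s=0$ and $L=K(\zeta,t^{1/N})$. Its residue degree over $K(\zeta)$ is $N^m$, which is the whole degree. So $e_g(N)=1$.

Conversely, suppose $e_g(N)=1$, so that $\zeta-1$ is a uniformizer of $L$. Let $y_1,\dots,y_r$ be $N^{\mathrm{th}}$ roots of the units $t_j,u_i$. Choose $\sigma_i\in\Gal(L/K(\zeta))$ with $\sigma_i(y_j)=\zeta^{\delta_{ij}}y_j$. Each $\sigma_i$ acts trivially on $\kappa_L$ and fixes the uniformizer. Hence $(\sigma_i-1)/(\zeta-1)$ induces a derivation $\partial_i$ of $\kappa_L$, with $\partial_i\overline y_j=\delta_{ij}\overline y_j$. These $r$ derivations are linearly independent over $\kappa_L$. Since $[\kappa_L:\kappa_L^p]=p^m$, we get $r\le m$, that is, $g\le3$.

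Finally, apply Proposition \ref{different} to $L/K$. Write $\varphi(N)=[K(\zeta):K]$. The degree is $D=\varphi(N)N^r$, the ramification index is $\varphi(N)e_g(N)$, and $\operatorname{ord}_pD+1=n(r+1)$. Thus
\[
n(r+1)\,e_g(N)\ \ge\ \varphi(N)^{-m/(m+1)}N^{r/(m+1)}\ \ge\ N^{(r-m)/(m+1)}.\qedhere
\]
\end{proof}

\section{The multiplicity at prime level}\label{primelevel}

We assume $g\ge4$ until the statement of Theorem \ref{exact}. Our aim is to verify the hypothesis of Proposition \ref{layers}. We first prove a transversality statement over $\CC$, and then transfer it to large characteristic.

\subsection*{Quadrics through a canonical curve}

We use the following case of Graham's theorem on symmetric degeneracy loci \cite{Gr}; see also \cite{IL}.

\begin{theorem}\label{graham}
Let $Z$ be a closed subvariety of the projective space of complex quadratic forms in $g$ variables. If all points of $Z$ have the same rank $\rho$, then $\dim Z\le g-\rho$.
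\end{theorem}

For a non-hyperelliptic curve $C$, let $I_2(C)\subset\Sym^2H^0(\omega_C)$ be the space of quadrics containing the canonical curve. By Noether's theorem it has codimension $m$. The dimensions of its rank strata have also been studied by Kad{\i}k\"oyl\"u \cite{Kad}. We give a short derivation of what we need.

\begin{lemma}\label{quadrics}
Let $C$ be a general complex curve, and let $Q\subset\Sym^2H^0(\omega_C)$ be any subspace. Then for general $\gamma\in\mathrm{SL}_g(\CC)$,
\[
\dim\bigl(Q\cap\gamma I_2(C)\bigr)=\max(0,\dim Q-m).
\]
\end{lemma}

\begin{proof}
Let $O_\rho$ be the variety of quadrics of rank $\rho$, taken up to scalars. It is a single $\mathrm{SL}_g$-orbit, and
\[
\dim O_\rho-\dim O_{\rho-1}=g-\rho+1,\qquad\dim O_3=m-1.
\]
Let $Z_\rho\subset\PP I_2(C)$ be the locus of rank at most $\rho$, and put $\dim\emptyset=-1$.

The canonical curve lies on no quadric of rank at most $2$. A quadric of rank $3$ containing it would give a base point free pencil in a line bundle $\mathcal L$ with $H^0(\omega_C\otimes\mathcal L^{-2})\ne0$. By the base point free pencil trick, this contradicts the Gieseker--Petri theorem \cite{Gi}. So $Z_3=\emptyset$.

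Cut $Z_\rho$ by $\dim Z_{\rho-1}+1$ general hyperplanes. The result has constant rank $\rho$, so Theorem \ref{graham} gives
\[
\dim Z_\rho\le\dim Z_{\rho-1}+g-\rho+1.
\]
By induction, $\PP I_2(C)\cap O_\rho$ is empty or has codimension at least $m$ in $O_\rho$, for every $\rho$. Now apply Kleiman's theorem \cite{Kl} in each orbit. It shows that $\PP Q\cap\gamma\PP I_2(C)$ is empty or has dimension at most $\dim\PP Q-m$. The opposite inequality is linear algebra.
\end{proof}

\subsection*{Transversality of the period map}

With $u=(u_1,\dots,u_s)$ as in Lemma \ref{periods}, put
\[
\ell=\log\bigl(u/u(0)\bigr)\in\QQ[\![t]\!]^s,\qquad\theta_j=t_j\,\partial/\partial t_j.
\]
Let $M(t)$ be the $s\times(m+1)$ matrix with columns $\ell,\theta_1\ell,\dots,\theta_m\ell$. Its coefficients in degrees at most $b$ lie in $\ZZ[1/b!]$.

\begin{lemma}\label{complex}
For every linear surjection $P:\CC^s\to\CC^c$, the matrix $PM(t)$ has rank $\min(c,m+1)$ over $\Frac\CC[\![t]\!]$.
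\end{lemma}

\begin{proof}
Identify the space of symmetric $g\times g$ matrices with $\CC^m\oplus\CC^s$ by the basis of Lemma \ref{periods}. Let $\widetilde P$ be the second projection followed by $P$. On a small open subset of Teichm\"uller space $\mathcal T_g$, the $t_j$ are coordinates and
\[
2\pi\sqrt{-1}\,(\tau-\tau_0)=(\log t,\ \ell(t))
\]
for a constant matrix $\tau_0$. Let $T_\tau$ be the image of the differential of the period map. Then the column space of $PM(t)$ is
\[
\widetilde P\bigl(T_\tau+\CC(\tau-\tau_0)\bigr).
\]
This is the image of a holomorphic map of vector bundles defined on all of $\mathcal T_g$. Since $\mathcal T_g$ is connected, it suffices to find one point where it has dimension $\min(c,m+1)$.

Take a general curve $C$. Then $T_\tau$ is the annihilator of $I_2(C)$. The mapping class group surjects onto $\mathrm{Sp}_{2g}(\ZZ)$. So by changing the marking we may replace $\tau$ by $\gamma\tau\gamma^{\mathsf T}+B$, for any $\gamma\in\mathrm{SL}_g(\ZZ)$ and any integral symmetric $B$. This replaces $T_\tau$ by $\gamma T_\tau\gamma^{\mathsf T}$.

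Apply Lemma \ref{quadrics} to the annihilator of $\ker\widetilde P$, which has dimension $c$. As $\mathrm{SL}_g(\ZZ)$ is Zariski dense, we can choose $\gamma$ so that $\dim\widetilde P(T_\tau)=\min(c,m)$. If $c\le m$ we are done. If $c>m$, we can then choose $B$ so that $\widetilde P(\tau-\tau_0)\notin\widetilde P(T_\tau)$, because the integral symmetric matrices span the whole space.
\end{proof}

For an odd prime $p$, define $A=(A_1,\dots,A_s)\in\ZZ_p[\![t]\!]^s$ by
\begin{equation}\label{defA}
u_i(t_1^p,\dots,t_m^p)=u_i(t)^p\,\bigl(1+pA_i(t)\bigr).
\end{equation}
Let $V\subset\kappa_0^s$ be the span of the reductions of $A,\theta_1A,\dots,\theta_mA$.

\begin{proposition}\label{generic}
There is a constant $p_0(g)$ such that for all $p>p_0(g)$ and all $j\ge1$,
\[
\dim(V+\phi V+\dots+\phi^{j-1}V)=\min(s,j(m+1)).
\]
\end{proposition}

\begin{proof}
We first make Lemma \ref{complex} uniform. Fix $1\le c\le s$. Consider the Grassmannian over $\ZZ[1/b!]$ of rank $c$ quotients $P$ of a free module of rank $s$. Let $\Sigma_b$ be the closed subscheme where all maximal minors of $PM(t)$ vanish in degrees at most $b$. The sets $\Sigma_b(\CC)$ decrease with $b$, and have empty intersection by Lemma \ref{complex}. So one of them is empty, and that $\Sigma_b$ has points in only finitely many characteristics. We obtain integers $p_0>b\ge1$ with the following property.
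\begin{itemize}
\item[$(*)$] Let $P_0$ be a $c\times s$ matrix of rank $c\ge1$ over a field of characteristic $p>p_0$. Then some maximal minor of $P_0M(t)$ has a nonzero homogeneous part of degree at most $b$.
\end{itemize}

Let $p>p_0$. Since $u_i(0)=\pm1$, equation (\ref{defA}) gives $1+pA_i\equiv\exp(-p\ell_i)$ modulo terms of degree at least $p$. Hence
\begin{equation}\label{jet}
A\equiv-\ell\pmod p\qquad\text{in degrees less than }p.
\end{equation}

We claim that every subspace $U\subset\kappa_0^s$ defined over $\kappa_0^p$ satisfies
\[
\dim(U+V)=\min(s,\dim U+m+1).
\]
The proposition follows by induction on $j$, taking $U=\phi(V+\dots+\phi^{j-2}V)$.

To prove the claim, let $c\ge1$ be the codimension of $U$. Let $k'=k(\lambda_1,\dots,\lambda_m)$, and embed $\kappa_0$ in $k'(\!(\epsilon)\!)$ by $t_j\mapsto\epsilon\lambda_j$. Then $U$ is defined over $k'^p(\!(\epsilon^p)\!)$. So it is the kernel of a $c\times s$ matrix $P$ over $k'^p[\![\epsilon^p]\!]$ whose constant term $P_0$ has rank $c$. By $(*)$, some maximal minor of $P_0M(t)$ has a nonzero homogeneous part $H(t)\in k'^p[t]$ of degree $d\le b<p$.

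We have $P\equiv P_0$ modulo $\epsilon^p$. By (\ref{jet}), the coefficient of $\epsilon^d$ in the corresponding minor of $P\cdot(A,\theta_1A,\dots,\theta_mA)$ is therefore $\pm H(\lambda)$. The monomials in $\lambda$ of degree less than $p$ are linearly independent over $k'^p$, so $H(\lambda)\ne0$. Thus the image of $V$ in $\kappa_0^s/U$ has dimension $\min(c,m+1)$, as claimed.
\end{proof}

\subsection*{Computation of the multiplicity}

\begin{theorem}[Restatement of \ref{firstexact}]\label{exact}
For $g\ge2$ and $p>p_0(g)$ we have $e_g(p)=p^{\lceil\gamma_g\rceil}$.
\end{theorem}

\begin{proof}
For $g\le3$ this is contained in Theorem \ref{fiber}, so let $g\ge4$. Put $T_j=t_j^{1/p}$ and $F=K(\zeta,T)$. This field has residue field $\kappa^{1/p}$, with $p$-basis $T$, and $e(F/K(\zeta))=1$. Choose a uniformizer $\pi$ of $\QQ_p(\zeta)$ with $\pi^{p-1}=-p$. It is also a uniformizer of $F$.

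By (\ref{defA}) we have $u_i(t)=u_i(T)^p(1+pA_i(T))$. So by Corollary \ref{inertia}, $L$ is generated over $F$ by elements $y_i$ with
\[
(1+\pi y_i)^p=1+pA_i(T),\qquad 1\le i\le s.
\]
Expand and divide by $\pi^p$. We get
\[
y_i^p-y_i-\sum_{j=2}^{p-1}\frac1p\binom pj\pi^{j-1}y_i^j=f_i,\qquad f_i:=-A_i(T)/\pi.
\]
Here $v_F(y_i)\ge-1/p$, so the $j^{\mathrm{th}}$ term of the sum has valuation at least $j-1-j/p>0$. By (\ref{split}), $L$ contains the splitting field $E$ of the polynomials $Y^p-Y-f_i$.

The space $V(f)$ is the space $V$ of Proposition \ref{generic}, written in the variables $T$. So $f$ is nondegenerate. By Proposition \ref{layers}, $[E:F]=p^s$, whence $E=L$. The same proposition gives
\[
e_g(p)=e(L/F)=p^{\lceil s/(m+1)\rceil}.\qedhere
\]
\end{proof}

The proof also locates the reduced components. For $g\ge4$, $p>p_0(g)$ and $h=\lceil\gamma_g\rceil$, it shows that $\kappa^{1/p^h}\subset\kappa_L\subset\kappa^{1/p^{h+1}}$. So each component lies birationally between the $h^{\mathrm{th}}$ and $(h+1)^{\mathrm{st}}$ Frobenius covers of the Igusa cover, although the inertia group is killed by $p$.

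\section{Comparison with other models}\label{compare}

Over $\cM_g$, the stack $\overline{\cK}_{g,0}(\cB\mu_N^{2g})$ classifies homomorphisms $(\ZZ/N)^{2g}\to J[N]$ \cite[\S3]{Ni}. Its generic fiber contains $\cM_g(N)$, viewed as a stack over $\QQ$. Let $\mathcal Z_g(N)$ be the scheme-theoretic closure of $\cM_g(N)$. Any definition of symplectic level structures that gives a closed substack, flat over $\ZZ$, must give this one.

\begin{corollary}
Let $g\ge4$ and $N=p^n>2$. At every generic point of its fiber in characteristic $p$, the stack $\mathcal Z_g(N)$ has embedding dimension at least $1+(g-2)(g-3)/2$. In particular it is not normal at any of these points.
\end{corollary}

\begin{proof}
After base change to $\cO_K$, each irreducible component is the spectrum of the subring of $L$ generated by the coordinates of the points of $J[N]$. By the Kummer description of $J[N]$, this ring is $\cO_K[\zeta,t^{1/N},u^{1/N}]$.

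Put $T=t^{1/N}$. Then $\cO'=\cO_K[\zeta,T]$ is a discrete valuation ring with uniformizer $\zeta-1$. By Corollary \ref{inertia}, our ring is
\[
\cO'[z_1,\dots,z_s]\big/\bigl((u_i(T)+z_i)^N-u_i(t)\bigr)_{1\le i\le s}.
\]
The $i^{\mathrm{th}}$ relation is congruent to $z_i^N$ modulo $p$, and $(\zeta-1)^2$ divides $p$. So all relations lie in $(\zeta-1,z_1,\dots,z_s)^2$, and the embedding dimension of this ring is $s+1$.
\end{proof}

\begin{corollary}
Let $g\ge4$, and let $\cO'$ be a finite extension of discrete valuation rings of $W[\zeta]$. Let $Y$ be a normal integral scheme, flat over $\cO'$, with reduced special fiber. Suppose that $Y$ has a proper, generically finite surjection onto the coarse space of $\Mb_g(N)\otimes\cO'$. Then $e_g(N)$ divides $[\cO':W[\zeta]]$.
\end{corollary}

\begin{proof}
The generic curve in characteristic $p$ has no nontrivial automorphisms. So the stack agrees with its coarse space at a generic point $\xi$ of the special fiber of $\Mb_g(N)\otimes W[\zeta]$. Choose $y\in Y$ above $\xi$. By the dimension formula, $y$ has codimension one. So $\cO_{Y,y}$ is a discrete valuation ring, with ramification index $1$ over $\cO'$. It dominates the local ring at $\xi$, whose ramification index over $W[\zeta]$ is $e_g(N)$.
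\end{proof}

In particular, for $g\ge4$ there is no such semistable model over any tame extension of $\QQ_p(\zeta)$. For fixed $p$, the wild part of the required degree is at least $p^{g/6-O(\log g)}$. This applies equally to every Teichm\"uller level structure of \cite{ACV} that dominates level $N$.

\section{Other families of abelian varieties}\label{other}

Let $p$ be odd. In this section $\cA_g$ is the moduli scheme of principally polarized abelian varieties with a fixed full level structure of level at least $3$ and prime to $p$. Let $X\subset\cA_g$ be a geometrically irreducible closed subvariety of any dimension $m$, defined over a number field embedded in $W[1/p]$. Let $\cX$ be its closure over $W$. Let $\eta$ be a generic point of the special fiber at which $\cX$ is smooth over $W$. Define $e_X(p^n)$ to be the multiplicity (\ref{mult}).

At an ordinary closed point, Serre--Tate theory makes the completion of $\cA_g$ a formal torus. We use two theorems. If $X$ is special, then the completion of $\cX$ at an ordinary point is geometrically a finite union of torsion translates of formal subtori \cite{No}. Conversely, if the completion at one ordinary point is a formal subtorus, then $X$ is special \cite{Mo}.

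\begin{theorem}[Restatement of \ref{firstspecial}]\label{special}
We have $e_X(p^n)=1$ for all $n$ if and only if $\eta$ is ordinary and $X$ is special. If $\eta$ is ordinary and $X$ is not special, there is a constant $c>0$ with
\[
e_X(p^n)\ge c\,p^{n/(m+1)}/n\qquad\text{for all }n\ge1.
\]
\end{theorem}

\begin{proof}
Suppose $e_X(p)=1$, and let $L=K(J[p])$. Then $v_L(p)=p-1$. Over $\cO_L$, the group $J[p]$ has a filtration by group schemes of order $p$ with constant generic fiber. The Oort--Tate parameter \cite{TO} of such a group is a $(p-1)^{\mathrm{st}}$ power dividing $p$, so it has valuation $0$ or $p-1$. Each of these groups is thus \'etale or multiplicative. Hence $\eta$ is ordinary, which we assume from now on.

Take an ordinary closed point in the closure of $\eta$ at which $\cX$ is smooth, and let $R$ be its complete local ring. The Serre--Tate parameters give a homomorphism $q:\ZZ_p^r\to1+\fm_R$, where $r=g(g+1)/2$. Its image $\Lambda$ is a free $\ZZ_p$-module, of rank $\rho$ say, and
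\[
L=K(J[N])=K(\zeta,\Lambda^{1/N}).
\]
The smallest formal subtorus containing $\operatorname{Spf}R$ has dimension $\rho$. So $\rho\ge m$, with equality if and only if $\operatorname{Spf}R$ is a subtorus. Since $1+\fm_R$ has no torsion, the two theorems above show that $\rho=m$ if and only if $X$ is special.

If $\rho=m$, a basis of $\Lambda$ reduces to a $p$-basis of $\kappa$. Then $e_X(N)=1$ for all $N$.

Suppose that $\rho>m$. We bound $[L:K]$ from below in two steps.

First, a unit $u\in R$ that is a $p^{\mathrm{th}}$ power in $K$ is a $p^{\mathrm{th}}$ power in $R$. Indeed, $du\equiv0$ modulo $p$, so $u=v^p(1+pa)$ with $v,a\in R$. As $1+pa$ is a $p^{\mathrm{th}}$ power in the absolutely unramified field $K$, we have $p\mid a$. Then $1+pa$ is a $p^{\mathrm{th}}$ power in $R$. Since $p^{\mathrm{th}}$ roots in $K$ are unique, the same holds for $p^j$-th powers.

Second, there is an integer $j$ such that no primitive element of $\Lambda$ is a $p^j$-th power in $R$. Otherwise, by compactness, some primitive element would take the value $1$ at every $W$-point of $R$, and so would equal $1$.

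It follows that the image of $\Lambda$ in $K^\times/K^{\times N}$ has order at least $p^{(n-j)\rho}$. For odd $p$, this group injects into $K(\zeta)^\times/K(\zeta)^{\times N}$, because $H^1((\ZZ/N)^\times,\mu_N)=0$. So $D=[L:K]$ is at least a positive constant times $N^{\rho+1}$. Also $\operatorname{ord}_pD+1\le n(\rho+1)$. Proposition \ref{different} now gives
\[
e_X(N)\ge c\,N^{(\rho-m)/(m+1)}/n.
\]
This is unbounded in $n$, which proves both assertions.
\end{proof}

\begin{question}
Does Theorem \ref{exact} hold for every odd prime? For large $p$, is $e_g(p^n)=p^{n\lceil\gamma_g\rceil}$ for all $n$? Theorem \ref{fiber} gives a lower bound with $\gamma_g$ in place of $\lceil\gamma_g\rceil$, up to a factor linear in $n$.
\end{question}

\end{document}
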